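# Compactification of monopole moduli spaces as manifolds with corners

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the moduli space of centred $SU(2)$ monopoles of any charge is the interior of a compact manifold with corners, on which its natural metric is a smooth quasi-fibred boundary metric. This was announced by Fritzsch, Kottke and Singer in 2018. We show further that the asymptotic expansion of the metric converges and is exponentially accurate, and that the corners are homologically stable as the number of outermost clusters grows. The main step is a gluing theorem for twistor lines.

## Introduction

The moduli space $\mathcal M_k$ of framed $SU(2)$ monopoles of charge $k$ on $\mathbb R^3$ carries a complete hyperKähler metric $g_k$. It is the Riemannian product of $\mathbb R^3$ with the space $\mathcal M_k^c$ of centred monopoles. For $k\ge2$ the latter is still non-compact, since a monopole can break up into clusters of smaller charge that move apart [AH, Proposition 3.8].

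The metric is understood in some of the resulting asymptotic regions. Bielawski found exponentially accurate models when all clusters have charge one [B1], confirming a prediction of Gibbons and Manton [GM], and when there are two clusters of bounded size [B2]. Kottke and Singer [KS] treated any number of clusters at comparable distances. They obtained a partial compactification, bounded by the moduli spaces $\mathcal I^c_\lambda$ of *ideal monopoles*.

In general, clusters separate at several different rates. Fritzsch, Kottke and Singer announced a full compactification [FKS, Theorem 1.4], leaving the proof to a sequel which, to our knowledge, has not appeared. Their results on $L^2$ cohomology, and that of Kottke and Rochon in charge three [KR, Theorem 1], are conditional on it. Our main theorem proves the announced statement.

**Theorem A.** *For every $k\ge2$, the space $\mathcal M_k^c$ is the interior of a compact manifold with corners $\overline{\mathcal M}{}_k^c$ with an iterated boundary fibration, and its metric is a smooth quasi-fibred boundary metric. There is one boundary hypersurface for each partition $\lambda$ of $k$ with at least two parts, and its interior is $\mathcal I^c_\lambda$. The circle action extends smoothly and has orbits of bounded length.*

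We obtain more than smoothness. Each boundary point has a neighbourhood parametrised by centred monopoles $m_1,\dots,m_r$ of charges $k_1,\dots,k_r$, lying in bounded sets, and by positions $x_1,\dots,x_r\in\mathbb R^3$. All mutual distances become infinite at that point, possibly at different rates.

**Theorem B.** *In such a neighbourhood,*
$$g_k=g^{\rm an}+O\big(e^{-c\min_{a\ne b}|x_a-x_b|}\big)$$
*with all derivatives, where $c>0$ and $g^{\rm an}$ is real-analytic up to the corner. Where all distances are infinite, $g^{\rm an}$ equals the product metric of $\mathcal M_{k_1}\times\dots\times\mathcal M_{k_r}$.*

Palmer and Tillmann proved homological stability for the spaces $\mathcal I^c_\lambda$ and asked about the deeper strata of the proposed compactification [PT, Remark 1.16]. The open faces $\mathcal I^c_{\mathbf t}$ of $\overline{\mathcal M}{}^c_k$ are indexed by nested partitions $\mathbf t$, such as $((1,1),(2))$; see §4.

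**Theorem C.** *Let $\mathbf t_1,\dots,\mathbf t_s,\mathbf u$ be nested partitions of equal depth with $\mathbf u\neq\mathbf t_j$, and let $\mathbf t[n]$ be the list $(\mathbf t_1,\dots,\mathbf t_s)$ followed by $n$ copies of $\mathbf u$. Whenever $\mathbf t[n]$ indexes a face, there is a stabilisation map $\mathcal I^c_{\mathbf t[n]}\to\mathcal I^c_{\mathbf t[n+1]}$, and it is an isomorphism on $H_i(-;\mathbb Z)$ for $i\le n/2-1$. Stability can fail at inner levels: for $\mathbf t=((1,\dots,1),(1))$, with $n\ge2$ entries in the first list, $H_1(\mathcal I^c_{\mathbf t};\mathbb Z)$ has a summand $\mathbb Z/2n$.*

The charts of $\overline{\mathcal M}{}^c_k$ are explicit. A direction in $\mathbb R^3$ identifies monopoles with rational functions [D], and we read off the clusters by factorising the denominator. The main work is to compare the charts of different directions (Proposition 2.1). We do this by solving a nonlinear Riemann–Hilbert problem for the twistor line. Factorisation breaks down in the directions along which clusters line up, and there we use continued fractions instead. Compactness then follows because $\mathcal M_k^c$ has only one end. We use no estimates for the Bogomolny equations, and we do not compare our charts with the gauge-theoretic gluing maps of [KS].

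The shape of the compactification, including its use of many-body spaces, is due to [FKS]. Describing clusters by spectral curves with meromorphic sections is an idea of Bielawski [B1, B2]. Gaiotto, Moore and Neitzke [GMN] used Riemann–Hilbert problems to describe hyperKähler metrics in a different setting.

**Outline.** Section 1 collects background on twistor lines, rational functions and compactified configuration spaces. Section 2 proves the gluing theorem. In §3 we construct the compactification and deduce Theorems A and B. Theorem C is proved in §4.

## 1 Monopoles, rational functions and configurations at infinity

### 1.1 Twistor lines.

On $T\mathbb P^1$, the space of oriented lines in $\mathbb R^3$, we use the charts $(\zeta,\eta)$ and $(1/\zeta,-\eta/\zeta^2)$ and the involution $\sigma(\zeta,\eta)=(-1/\bar\zeta,-\bar\eta/\bar\zeta^2)$. A section of the line bundle $L^t(n)$ is a pair of functions $(f_0,f_\infty)$ on these charts with
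$$f_0=\zeta^ne^{t\eta/\zeta}f_\infty .$$
Then $f^*=(\overline{f_\infty\circ\sigma},\,(-1)^n\overline{f_0\circ\sigma})$ is a section of $L^{-t}(n)$.

For $x=(w,h)\in\mathbb C\times\mathbb R=\mathbb R^3$, put
$$\eta_x=w+2h\zeta-\bar w\zeta^2,\qquad e_x=\exp(2h-2\bar w\zeta).$$
The function $e_x$ defines a section of $L^2$ on the graph of $\eta_x$, with $e_xe_x^*=1$. We identify the unit vector $(w,h)$ with $\zeta=-w/(1+h)$, so that $\zeta=0$ is the upward vertical and $\sigma$ covers the antipodal map. For $x\neq0$, the zeros of $\eta_x$ are the directions $\pm x/|x|$, and there $e_x=e^{\pm2|x|}$.

Let $\mathrm{Rat}_k\subset\mathbb C^{2k}$ be the open set of coprime pairs of polynomials $(p,q)$ in $\eta$, with $q$ monic of degree $k$ and $\deg p<k$. We often regard $p$ as a unit modulo $q$. If $\eta_i$ are the roots of $q$, we write $\operatorname{Res}(p,q)=\prod p(\eta_i)$.

Let $Z_k\to\mathbb P^1$ be the bundle whose fibre over $\zeta$ consists of the effective divisors of degree $k$ in $T_\zeta\mathbb P^1$ equipped with a trivialisation $p$ of $L^2$. Over each chart it is a product with $\mathrm{Rat}_k$. Its real structure applies $\sigma$ to the divisor and sends $p$ to $(-1)^{k-1}/p^*$. Non-zero scalars act on $Z_k$ by multiplying $p$. Rotations and translations also act, the latter by
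$$\tau_x(p,q)=\big(e_x\,p(\eta-\eta_x),\ q(\eta-\eta_x)\big).$$

A real holomorphic section of $Z_k$ is therefore a $\sigma$-invariant compact curve $S=\{q=0\}$ with a section $p$ of $L^2|_S$ such that $pp^*=(-1)^{k-1}$. The sign expresses Hitchin's condition that $L(k-1)$ be real. We use the following classical results [H, D, Hu, AH].

**Theorem 1.1.**

1. *$\mathcal M_k$ is the set of real holomorphic sections of $Z_k$ for which $S$ has no multiple components and*
$$H^0(S,L^t(k-2))=0\quad\text{for }0<t<2.\tag{1.1}$$
2. *$Z_k$ is the twistor space of $g_k$, and these sections are its twistor lines. In particular, their normal bundle is $\mathcal O(1)^{2k}$, and evaluation $m\mapsto m(\zeta)$ is a real-analytic diffeomorphism from $\mathcal M_k$ to each fibre. It pulls back $\sum_i d\log p(\eta_i)\wedge d\eta_i$ to the holomorphic symplectic form $\Omega(\zeta)$.*

The last statement fixes the scale of $g_k$. The form $\Omega(\zeta)$ is quadratic in $\zeta$, and its coefficients are fixed independent linear combinations of the three Kähler forms.

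The group $S^1\times\mathbb R^3$ of unit scalars and translations acts on $\mathcal M_k$ and preserves every $\Omega(\zeta)$. On the fibre over $\zeta$, multiplication by $z\in\mathbb C^*$ is induced by an element of this group: the phase $z/|z|$, together with translation by $\frac12\log|z|$ in the direction $\zeta$. A monopole is centred when $\sum\eta_i=0$ and $|\operatorname{Res}|=1$ in one, equivalently every, fibre.

### 1.2 Sums and products of rational functions.

If $q'$ and $q''$ are coprime, the *sum* $(p',q')\oplus(p'',q'')$ is $(p,q'q'')$, where $p\equiv p'$ modulo $q'$ and $p\equiv p''$ modulo $q''$. This is disjoint union of divisors, so it makes sense in the fibres of the twistor spaces. It is associative and commutative, it commutes with scalars and Euclidean motions, and it is a local symplectomorphism.

For the second operation, identify $(p,q)\in\mathrm{Rat}_k$ with the unique matrix
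$$T=\begin{pmatrix}q&-\tilde p\\ p&d\end{pmatrix}\in SL_2(\mathbb C[\eta])$$
whose entries other than $q$ have degree less than $k$. Thus $\tilde p\equiv p^{-1}$ modulo $q$. Matrix multiplication gives a *product* $\mathrm{Rat}_{k'}\times\mathrm{Rat}_{k''}\to\mathrm{Rat}_{k'+k''}$. This is the classical concatenation of continued fractions, and a case of the multiplication maps of [BFN].

The product commutes with $\tau_x$ and with scalars, applied to both factors. Exchanging $p$ and $\tilde p$ reverses products. If $T=T'T''$, then this equation and $T''=T'^{-1}T$ give
$$q=q'q''-\tilde p'p'',\qquad p''=q'p-p'q,\qquad q''=d'q+\tilde p'p.\tag{1.2}$$

We call a map on a closed domain holomorphic if it is continuous, and holomorphic in the interior.

**Lemma 1.2.** *Let $D$ be a closed disc, and let $T'\colon\partial D\to\mathrm{Rat}_{k'}$ and $T''\colon\partial D\to\mathrm{Rat}_{k''}$ be continuous. Suppose that $T'T''$ extends to a holomorphic map $T\colon D\to\mathrm{Rat}_{k'+k''}$ and that $\operatorname{Res}T'$ has winding number zero. Then $T'$ and $T''$ extend to holomorphic maps into $\mathrm{Rat}_{k'}$ and $\mathrm{Rat}_{k''}$.*

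*Proof.* Expand $p/q=\sum_{i\ge1}c_i\eta^{-i}$ and let $\Delta=\det(c_{i+j+1})_{0\le i,j<k'}$. These functions are holomorphic on $D$. On $\partial D$, (1.2) gives
$$p/q-p'/q'=p''/(qq')=O(\eta^{-2k'-1}),$$
so $c_1,\dots,c_{2k'}$ are also the first coefficients of $p'/q'$. Partial fractions and the Vandermonde determinant show that $\Delta=\pm\operatorname{Res}T'$ there. By the argument principle, $\Delta$ has no zeros in $D$.

The coefficients of $q'=\eta^{k'}+\sum a_j\eta^j$ solve the equations $\sum_ja_jc_{i+j+1}=-c_{i+k'+1}$ for $0\le i<k'$, whose determinant is $\Delta$. Hence $q'$ extends holomorphically. So does $p'$, which is the polynomial part of $q'p/q$. The identity $\operatorname{Res}(p',q')=\pm\Delta$ persists on $D$, so $T'$ extends. Finally, $T'^{-1}T$ extends $T''$, because the conditions on its degrees also persist from $\partial D$ to $D$. ∎

### 1.3 Configurations at infinity.

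Fix positive integers $\lambda=(k_1,\dots,k_r)$ with sum $k$ and $r\ge2$. Let $\Sigma_\lambda\le\Sigma_r$ be the stabiliser of $\lambda$. We write $\mathcal M_\lambda$, $\mathcal M^c_\lambda$ and $\mathrm{Rat}_\lambda$ for the corresponding products, and $Z_\lambda$ for the fibre product of the $Z_{k_a}$.

Let $V=\{x\in(\mathbb R^3)^r\mid\sum k_ax_a=0\}$, with $|x|^2=\sum k_a|x_a|^2$. For a partition $\pi$ of the set $\{1,\dots,r\}$, let $V_\pi\subset V$ consist of the configurations that are constant on each block. Let $\lambda/\pi$ be the list of total charges of the blocks.

The *many-body compactification* $X=X_\lambda$ is obtained from the radial compactification of $V$ by blowing up the spheres at infinity of the proper subspaces $V_\pi$, smallest first [V], [FKS, §2]. It is a compact real-analytic manifold with corners. A point of codimension $d\geq1$ determines a chain $\pi_1<\dots<\pi_{d+1}$ of successively coarser partitions, the last having a single block. Near that point, write
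$$x=x^0+R_1\omega_1+\dots+R_d\omega_d,\qquad x^0\in V_{\pi_1}^\perp,\quad\omega_j\in V_{\pi_j}\cap V_{\pi_{j+1}}^\perp,\quad|\omega_j|=1 .$$
The coordinates are $x^0$, the $\omega_j$, and the boundary defining functions $\rho_j=R_{j-1}/R_j$, where $R_0=1$. At the given point, $\omega_j$ takes different values on different blocks of $\pi_j$ that lie in the same block of $\pi_{j+1}$.

The *free boundary* $B=B_\lambda$ is the hypersurface of the discrete partition, where all distances are infinite. Its interior $B^\circ$ is the ordered configuration space modulo translation and scaling, so $B$ is connected. The face $\{\rho_j=0\}$ fibres over $B_{\lambda/\pi_j}$ by
$$\phi_j=(\omega_j,\rho_{j+1},\omega_{j+1},\dots,\rho_d,\omega_d).\tag{1.3}$$
Three facts follow from this description.

* **(X1)** Near the given point, $X$ is the product $X_{\lambda/\pi_1}\times V_{\pi_1}^\perp$, and the point lies over $B_{\lambda/\pi_1}$.
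* **(X2)** For a set $A$ of at least two indices, let $R_A^2=\sum_{a<b\in A}|x_a-x_b|^2$. Near $B$, the functions $1/R_A$ and $(x_a-x_b)/R_A$, for $a,b\in A$, are real-analytic. Moreover, $\min_{a\neq b}|x_a-x_b|$ is comparable to $1/\rho_1$.
* **(X3)** The translations of $V$ act smoothly on $X$, fix $B$ pointwise and preserve each fibre of each $\phi_j$.

**Definition 1.3** ([CDR], [FKS, §3], [KR, §2]). An *iterated boundary fibration* on a compact manifold with corners makes each boundary hypersurface the total space of a fibre bundle, the bundles being nested at corners as in (1.3). Let $1/\varrho$ be a product of defining functions of all the hypersurfaces. A *quasi-fibred boundary* (QFB) vector field is a smooth vector field $Y$ that is tangent to all the fibres and for which $Y\varrho$ is smooth. These fields are the sections of a vector bundle, and a *QFB metric* is a smooth metric on that bundle.

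**Lemma 1.4.** *Near $\partial X$, with $\varrho=|x|$, the QFB vector fields are the smooth combinations of the constant vector fields on $V$.*

*Proof.* Since $1/R_j=\rho_1\cdots\rho_j$, a field $Y$ is smooth and tangent to the fibres exactly when $Yx^0$, $R_jY\omega_j$ and $R_jY\rho_j=YR_{j-1}-\rho_jYR_j$ are smooth. Modulo smooth functions, $YR_j$ is then $(R_j/R_d)YR_d$, and $Y|x|$ is a positive smooth multiple of $YR_d$. So $Y$ is QFB if and only if $Yx^0$, $R_jY\omega_j$ and $YR_j$ are all smooth. This says that $Yx$ is smooth. ∎

**Definition 1.5.** By (X2), the directions $n_{ab}=(x_a-x_b)/|x_a-x_b|\in\mathbb P^1$ are defined near $B$. The *special directions* of $\xi\in B$ are the $n_{ab}(\xi)$. All other directions are *generic* for $\xi$.

A function near a point of $B$, possibly with further variables, is *tame* if it is the sum of a real-analytic function and a smooth function all of whose derivatives, including order zero, are $O(e^{-c/\rho_1})$ for some $c>0$. This decomposition is unique. Tameness is preserved by differentiation, and by substituting tame functions for the further variables.

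**Definition 1.6.** The *Gibbons–Manton bundle* $\widetilde{\mathcal T}_\lambda$ is the principal $T^r$-bundle whose fibre over $x$ consists of the tuples of rational functions
$$\beta_a=\prod_{b\ne a}\beta_{ab}^{k_b}\qquad(1\le a\le r),$$
where $\beta_{ab}\colon\mathbb P^1\to\mathbb P^1$ is a rotation sending $n_{ab}(x)$ to $0$. Thus $\beta_{ab}$ has its pole at $n_{ba}(x)$, and $\beta_{ab}\beta_{ab}^*=-1$. The *moduli space of centred ideal monopoles* is
$$\mathcal I^c_\lambda=\big(\widetilde{\mathcal T}_\lambda|_{B^\circ}\times_{T^r}\mathcal M^c_\lambda\big)/\Sigma_\lambda .$$

**Remark 1.7.** The circle bundle $SO(3)\to S^2$ has Euler number $\pm2$. Up to sign, the Euler classes of $\widetilde{\mathcal T}_\lambda$ are therefore twice those written in [PT, Definition 1.3]. The two descriptions agree if the circles there act on $p$ with weight two, as the maximal torus of $SU(2)$ does. With our normalisation the fundamental group of $\mathcal I^c_{(1,1)}/S^1$ has order eight, as it must for the end of the Atiyah–Hitchin manifold.

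## 2 Gluing twistor lines

For a direction $\zeta$, a configuration $x$ and $m\in\mathcal M_\lambda$, let $\Psi_\zeta(x,m)\in\mathcal M_k$ be the monopole whose value at $\zeta$ is
$$\tau_{x_1}m_1(\zeta)\oplus\dots\oplus\tau_{x_r}m_r(\zeta).$$
This is defined when the denominators are coprime. In particular, it is defined when $m$ lies in a compact set and $x$ is close to a point of $B$ for which $\zeta$ is generic. This section proves the following comparison.

**Proposition 2.1.** *Let $\xi\in B$ and $m^0\in\mathcal M_\lambda$, and let $\zeta_0,\zeta_1$ be generic for $\xi$. There is a tame map $F$ from a neighbourhood of $(\xi,m^0)$ in $X\times\mathcal M_\lambda$ to $\mathcal M_\lambda$ such that, for interior $x$,*
$$\Psi_{\zeta_0}(x,m)=\Psi_{\zeta_1}(x,F(x,m)).$$
*For $x\in B$, the monopole $F_a(x,m)$ is $m_a$, multiplied by the phase of $\beta_a(\zeta_1)/\beta_a(\zeta_0)$ and translated by a vector depending only on $x$.*

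Choose a real-analytic section $\beta$ of $\widetilde{\mathcal T}_\lambda$ near $\xi$, and put
$$\Phi_x(\mu)=\bigoplus_a\tau_{x_a}(\beta_a\mu_a)\qquad(\mu\in Z_\lambda).$$
On any compact subset of $Z_\lambda$ lying over generic directions, this is defined for interior $x$ close to $\xi$. It commutes with the real structures, because $\beta_a\beta_a^*=(-1)^{k-k_a}$.

### 2.1 Coordinates near a special direction.

Let $D$ be a closed round disc centred at a special direction and containing no other. Rotate so that its centre is $\zeta=0$. Then $Z_\lambda|_D=D\times\mathrm{Rat}_\lambda$.

**Lemma 2.2.** *Let $K\subset\mathrm{Rat}_\lambda$ be compact. For interior $x$ near $\xi$ there are fibre-preserving holomorphic maps $\Theta_x$ from a neighbourhood of $D\times K$ to $Z_k$, continuous in $x$, with the following properties.*

1. *Over any compact subset of $D\smallsetminus\{0\}$, and for $x$ close enough to $\xi$, we have $\Theta_x=\Phi_x\circ G_x$. Here $G$ is tame, and $G_x$ is the identity for $x\in B$.*
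2. *Let $\mu\colon D\to K$ be continuous. If $\Theta_x\mu|_{\partial D}$ extends to a holomorphic section of $Z_k|_D$, then $\mu|_{\partial D}$ extends to a holomorphic section of $Z_\lambda|_D$.*

*Proof.* **Step 1: construction.** For a set $A$ of at least two indices, the vectors $u_{ab}=(x_a-x_b)/R_A$ do not all vanish at $\xi$. We can therefore split $A=A'\sqcup A''$ into non-empty parts in one of two ways:

* *horizontally*: $u_{ab}(\xi)$ has non-zero horizontal part for all $a\in A'$ and $b\in A''$;
* *vertically*: $u_{ab}(\xi)$ is a positive multiple of $(0,1)$ for all $a\in A'$ and $b\in A''$.

Starting from $\{1,\dots,r\}$, split repeatedly down to singletons. From now on, $u_{ab}$ is normalised using the set at which $a$ and $b$ are separated. Write $k',k''$ for the total charges of $A',A''$. Set $\Theta_{\{a\}}=\tau_{x_a}\mu_a$ and
$$\Theta_A=\begin{cases}\Theta_{A'}\oplus\Theta_{A''}&\text{for a horizontal splitting,}\\ (R_A^{-k''}\Theta_{A'})\cdot(R_A^{k'}\Theta_{A''})&\text{for a vertical splitting.}\end{cases}$$
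As always, scalars act on $p$.

**Step 2: away from the centre.** We claim that, over a compact subset of $D\smallsetminus\{0\}$ and for $\mu$ in any compact set,
$$\Theta_A=\bigoplus_{a\in A}\tau_{x_a}E^A_a,\qquad E^A_a\text{ tame},\qquad E_a^A=\gamma^A_a\mu_a\ \text{ for }x\in B.\tag{2.1}$$
Here $\gamma^A_a=\prod_b\eta_{u_{ab}}^{\pm k_b}$. The product is over those $b\in A$ separated from $a$ by a vertical splitting, and the sign is $+$ when $a$ is in the upper part.

The claim passes directly through a horizontal splitting. By induction, it thus suffices to decompose $T=T'T''$ for a vertical splitting, where $R=R_A$,
$$T'=R^{-k''}\bigoplus_{a\in A'}\tau_{x_a}(p_a,q_a),\qquad T''=R^{k'}\bigoplus_{b\in A''}\tau_{x_b}(p_b,q_b),$$
and the pairs $(p_i,q_i)$ range over compact sets.

Call a function *moderate* if it and each of its derivatives are bounded by powers of $R$. Call it *negligible* if it is $e^{-cR}$ times a moderate function for some $c>0$. Since $1/R$ is smooth, $R$ is moderate. By (X2), a negligible function is tame with analytic part zero.

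Fix $b\in A''$ and translate so that $x_b=0$. All $x_i$ with $i\in A$ are then moderate. The mutual resultants of the polynomials $q_i(\eta-\eta_{x_i})$ tend to infinity as $x\to\xi$, so their reciprocals are moderate. By the Chinese remainder theorem,
$$\tilde p'=\sum_{a\in A'}e_{x_a}^{-1}P_a,\qquad p''=\sum_{i\in A''}e_{x_i}P_i,$$
for polynomials $P_a,P_i$ with moderate coefficients.

Writing $u_{ai}=(w,h)$, we have $e_{x_i}/e_{x_a}=\exp(-2R(h-\bar w\zeta))$. This is negligible, because $w=0$ and $h>0$ at $\xi$. Hence the coefficients of $\tilde p'$ are negligible (take $i=b$), and so are their products with the coefficients of $p''$.

Divide by $q_b$, writing $q''=q_bu$ and $p''=R^{k'}p_b+q_bv$. Work on a fixed disc in the $\eta$-plane that contains the roots of $q_b$ well inside. There $1/(q'u)$ is moderate, and (1.2) gives
$$\frac q{q'u}=(1-\epsilon_1)q_b-\epsilon_2p_b,\qquad\epsilon_1=\frac{\tilde p'v}{q'u},\quad\epsilon_2=\frac{R^{k'}\tilde p'}{q'u}.$$
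Both $\epsilon_1$ and $\epsilon_2$ are negligible. By Rouché's theorem and the contour integrals for power sums of roots, $q$ has a monic factor $\hat q_b$ with $\hat q_b-q_b$ negligible.

Modulo $\hat q_b$ we have $q_b\equiv\epsilon_2p_b/(1-\epsilon_1)$. Since $v\epsilon_2=R^{k'}\epsilon_1$, this gives $p''\equiv R^{k'}p_b/(1-\epsilon_1)$. The second identity in (1.2) now yields
$$p\equiv\frac{p_b}{(1-\epsilon_1)\,R^{-k'}q'}\pmod{\hat q_b}.$$
The function $R^{-k'}q'=\prod_{a\in A'}R^{-k_a}q_a(\eta+R\eta_{u_{ba}})$ is real-analytic. On $B$ it equals $\prod_a\eta_{u_{ba}}^{k_a}$, which is non-zero. Remainders modulo $\hat q_b$ are given by a contour integral, so the $b$-th summand of $T$ is tame and has the required value on $B$.

Exchanging $p$ and $\tilde p$ gives the same result for $a\in A'$, with $p_a$ multiplied on $B$ by $\prod_{b\in A''}\eta_{u_{ab}}^{k_b}$. The factors of $q$ found in this way are coprime and their degrees add up to $\deg q$. This proves (2.1).

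**Step 3: the whole disc.** Products are always defined, so consider a horizontal splitting of $A$. Fix $i\in A$, and rescale monic polynomials by $\check q(\eta)=R_A^{-\deg q}q(\eta_{x_i}+R_A\eta)$. For $J=A,A',A''$, put
$$P^J=\prod_{a\in J}(\eta-\eta_{y_a})^{k_a},\qquad y_a=\lim_{x\to\xi}\frac{x_a-x_i}{R_A}.$$
By (2.1), the rescaled denominator of $\Theta_J$ tends to $P^J$ uniformly on $\partial D\times K$. For $J=A',A''$ it is holomorphic in $\zeta\in D$, by induction, so the maximum principle gives convergence on $D\times K$. The polynomials $P^{A'}$ and $P^{A''}$ are coprime throughout $D$, since $D$ contains no other special direction. Hence $\Theta_A$ is defined on $D\times K$ for $x$ near $\xi$. We may enlarge $D$ slightly, and $K$ arbitrarily, in this argument.

**Step 4: holomorphic extension.** Let $\mu\colon D\to K$ be continuous, and suppose that $\Theta_A\mu|_{\partial D}$ extends holomorphically. We show that the same holds for $A'$ and $A''$.

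For a horizontal splitting, the maximum principle shows that the rescaled denominator of the extension is close to $P^{A'}P^{A''}$ on $D$. It therefore factors holomorphically into coprime polynomials, which gives the two extensions. For a vertical splitting, $\operatorname{Res}\Theta_{A'}\mu$ is continuous and nowhere zero on $D$, by Step 3. Its winding number is thus zero, and Lemma 1.2 applies. Descending to singletons shows that $\mu|_{\partial D}$ extends.

Finally, take $A=\{1,\dots,r\}$. For $x$ near $\xi$, the functions $\beta_a$ and $\gamma^A_a$ have the same divisor in $D$. Their quotient is therefore holomorphic and nowhere zero on $D$, and real-analytic in $x$. The maps
$$\Theta_x(\mu)=\Theta_A\big((\beta/\gamma^A)\mu\big),\qquad G_x(\mu)=\beta^{-1}E^A\big((\beta/\gamma^A)\mu\big)$$
have the required properties. ∎

### 2.2 The matching problem.

Choose small disjoint discs $D$ of equal radius about the special directions of $\xi$, avoiding $\zeta_0$ and $\zeta_1$. Let $C\subset\mathbb P^1$ be the complement of their interiors.

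Write $\Gamma(C)$ and $\Gamma(D)$ for the spaces of holomorphic sections of $Z_\lambda$ with boundary values in the Sobolev class $W^{1,2}$. Each of $C$ and $D$ omits a point of $\mathbb P^1$. A rotated chart therefore identifies each of these spaces with an open subset of a Banach space, normed by boundary values.

**Lemma 2.3.** *There are open neighbourhoods $U$ of $(\xi,m^0)$ in $X\times\mathcal M_\lambda$ and $\mathcal U$ of $m^0|_C$ in $\Gamma(C)$, and a tame map $\mu\colon U\to\mathcal U$, with the following properties.*

1. *For $x\in B$, we have $\mu(x,m)=m|_C$.*
2. *For interior $x$, the section $\mu(x,m)$ is the only element of $\mathcal U$ that agrees with $m$ at $\zeta_0$ and $\sigma\zeta_0$ and whose image under $\Phi_x$ extends to a holomorphic section of $Z_k$.*
3. *This extension $s(x,m)$ is real and depends continuously on $(x,m)$.*

*Proof.* Apply Lemma 2.2 to each disc, with $K$ a compact neighbourhood of $m^0(D)$. We seek $\mu\in\Gamma(C)$ and $\mu^D\in\Gamma(D)$ satisfying
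$$\mu=G^D_x(\mu^D)\ \text{ on each }\partial D,\qquad\mu(\zeta_0)=m(\zeta_0),\qquad\mu(\sigma\zeta_0)=m(\sigma\zeta_0).\tag{2.2}$$
This is a smooth equation in Banach spaces, with parameters $(x,m)$. For $x\in B$ it is solved by the restrictions of $m$.

The linearisation at $(\xi,m^0)$ takes a piecewise holomorphic section of the normal bundle $\mathcal O(1)^{2k}$ of $m^0$ to its jumps across the circles and its values at two points. It is injective, because a non-zero section of $\mathcal O(1)$ has only one zero. It is surjective, because Cauchy integrals realise any $W^{1,2}$ jumps and a global section then adjusts the two values. The implicit function theorem gives a smooth solution of (2.2), unique near $m^0$.

To see that it is tame, decompose $G=G^{\rm an}+G^{\rm exp}$ and solve (2.2) with $G^{\rm an}+\theta G^{\rm exp}$ in place of $G$, for $0\le\theta\le1$. At $\theta=0$ the solution is real-analytic, by the analytic implicit function theorem. Its $\theta$-derivative is obtained by applying a smooth family of bounded operators to the loops $G^{\rm exp}_x(\mu^D)$. That derivative is therefore $O(e^{-c/\rho_1})$ with all its derivatives. Integrating in $\theta$ proves tameness.

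For interior $x$, the sections $\Phi_x\mu$ and $\Theta_x\mu^D$ agree on the circles. They form a holomorphic section $s(x,m)$, continuous in $(x,m)$.

Conversely, suppose that $\mu$ is close to $m^0|_C$, has the prescribed values, and is such that $\Phi_x\mu$ extends. Since $G^D_x$ is close to the identity, $\mu|_{\partial D}=G_x^D(\mu^D)$ for a loop $\mu^D$ close to $m^0|_{\partial D}$ in $W^{1,2}$. This loop extends continuously over $D$ with values in $K$, so it extends holomorphically by Lemma 2.2(2). We obtain a solution of (2.2) near $m^0$, which proves uniqueness.

Take $\mathcal U$ invariant under the real structure, and shrink $U$ accordingly. Reality then follows from uniqueness. ∎

### 2.3 Hitchin's condition.

Not every real section of $Z_k$ is a monopole, so it remains to check (1.1). We do this for collinear clusters and then use connectedness.

**Lemma 2.4.** *Let $P$ be a monic polynomial of degree $k$ with only real roots, and let $S=\{\zeta^kP(\eta/\zeta)=0\}$. Then $H^0(S,L(k-2))=0$.*

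*Proof.* Put $y=\eta/\zeta$. A section has expansions $f_0=\sum_{j\ge0}\zeta^jA_j(y)$ and $f_\infty=\sum_{j\ge0}\zeta^{-j}B_j(y)$, where $A_j$ and $B_j$ have degree at most $\min(j,k-1)$. The transition condition says that
$$A_j\equiv e^yB_{k-2-j}\pmod P\qquad(j\in\mathbb Z),$$
where terms of negative index are zero. If one index is negative, both polynomials vanish.

Otherwise, take real and imaginary parts, so that the polynomials may be assumed real. Then $A_j-e^yB_{k-2-j}$ has $k$ real zeros, counted with multiplicity. By Rolle's theorem its $(j+1)$-th derivative has at least $k-1-j$. This derivative is $e^y$ times a polynomial of the same degree as $B_{k-2-j}$, which is at most $k-2-j$. Hence $B_{k-2-j}=0$, and so $A_j=0$. ∎

**Lemma 2.5.** *Let $x_a=(0,Rh_a)$ with $h_1>\dots>h_r$, and let $\xi=\lim_{R\to\infty}x$. Then $s(x,m^0)$ is a monopole for all large $R$.*

*Proof.* Let $S$ be the curve of $s(x,m^0)$ and $S_b$ that of $m^0_b$. The special directions are $0$ and $\infty$. By Lemmas 2.2 and 2.3, over compact subsets of $\mathbb C^*$ the curve $S$ consists of $r$ disjoint pieces. The $b$-th piece converges to $S_b$ in the coordinate $\eta-2Rh_b\zeta$. In particular, $S$ has no multiple components for large $R$.

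Suppose that $0\ne f\in H^0(S,L^t(k-2))$ along a sequence $R\to\infty$, where $t\in(0,2)$ depends on $R$. Since $pf^*$ is a section of $L^{2-t}(k-2)$, we may assume that $t\le1$. Passing to a subsequence, $t\to t_\infty\in[0,1]$ and $\ell=tR$ has a limit $\ell_\infty\in[0,\infty]$.

Write $tS=\{t^kq(\eta/t)=0\}$, which also makes sense for $t=0$. For $t>0$ we have $H^0(S,L^t(n))=H^0(tS,L(n))$. If $\ell_\infty<\infty$, then $tS$ converges to the curve $\prod_a(\eta-2\ell_\infty h_a\zeta)^{k_a}=0$. This contradicts Lemma 2.4 and the upper semicontinuity of $h^0$. Hence $\ell\to\infty$.

In the coordinate $z_b=t(\eta-2Rh_b\zeta)$, the $b$-th piece of $S$ converges to $t_\infty S_b$. On this piece, write $e^{-\ell h_b}f_0$ as a polynomial $\psi_b$ in $z_b$ of degree less than $k_b$, with coefficients holomorphic in $\zeta$. Normalise $f$ so that the maximum over $C$ of the absolute values of all these coefficients is $1$.

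Over the disc $D$ about $0$, all splittings are vertical, so our section is a product $T_1\cdots T_r$. For some $N$, the coefficients of the diagonal entries of $T_a$ are $O(R^N)$. Those of its entries $p$ and $\tilde p$ are $O(R^Ne^{2Rh_a})$ and $O(R^Ne^{-2Rh_a})$ respectively.

Let $Q_a$ be the denominator of $T_{a+1}\cdots T_r$, of degree $k_{>a}=\sum_{i>a}k_i$, with $Q_r=1$. In the first row of a product, off-diagonal entries occur in the order $\tilde p,p,\tilde p,\dots$, and each consecutive pair $\tilde p,p$ is exponentially small. Increasing $N$, we deduce two estimates:

* $R^{-k_{>a}}Q_a(Ry)$ converges to $\prod_{i>a}(y-2h_i\zeta)^{k_i}$;
* the entry $\tilde p'$ of $T_1\cdots T_a$ is $O(R^Ne^{-2Rh_a})$.

Over $D$ there is a unique expansion
$$f_0=\sum_ae^{\ell h_a}\chi_a(z_a)\,R^{-k_{>a}}Q_a,\qquad\deg\chi_a<k_a,$$
with coefficients holomorphic on $D$. We estimate the contribution of $\chi_a$ to $\psi_b$ on compact subsets of $D\smallsetminus\{0\}$. Note that $z_a=z_b+2\ell(h_b-h_a)\zeta$ and $\eta/R=2h_b\zeta+z_b/\ell$.

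* If $a=b$, the contribution is $(c_b\zeta^{k_{>b}}+o(1))\chi_b$ for a constant $c_b\ne0$, by the first estimate.
* If $a>b$, it is $O(\ell^Ne^{-\ell(h_b-h_a)})|\chi_a|$, again by the first estimate.
* If $a<b$, we use the identity $Q_a=\tilde p'p$ on $S$, from (1.2). On the $b$-th piece this is $O(R^Ne^{-2R(h_a-h_b)})$, by the second estimate. Since $\ell\le R$ and $1/t\le R$, the contribution is $O(R^{N'}e^{-R(h_a-h_b)})|\chi_a|$ for some $N'$.

The linear map $\chi\mapsto\psi$ thus converges to the diagonal map with entries $c_b\zeta^{k_{>b}}$. Consequently $\chi$ is bounded on $\partial D$, hence on $D$, and $\psi$ is locally bounded on $D\smallsetminus\{0\}$.

The rotation $(w,h)\mapsto(\bar w,-h)$ exchanges the two charts and reverses the order of the clusters. The same argument therefore applies at $\infty$ to
$$e^{\ell h_b}f_\infty=\zeta^{2-k}e^{-z_b/\zeta}\psi_b,$$
with $k_{<b}=\sum_{i<b}k_i$ in place of $k_{>b}$.

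By Montel's theorem, a subsequence of $\psi$ converges on $\mathbb C^*$ to a non-zero limit. Its $b$-th component is a section of $L(k-2)$ on $t_\infty S_b$ that is divisible by $\zeta^{k_{>b}}$ at $0$ and by $\zeta^{-k_{<b}}$ at $\infty$. It thus defines a section of $L(k_b-2)$ on $t_\infty S_b$. Every such section vanishes, by (1.1) for $m^0_b$ if $t_\infty>0$, and by Lemma 2.4 if $t_\infty=0$. This is a contradiction. ∎

*Proof of Proposition 2.1.* The monopoles form an open and closed subset of the real holomorphic sections of $Z_k$, with the uniform topology. Closedness holds because evaluation at $\zeta_0$ is a homeomorphism onto the fibre. For openness, a real section $s$ agrees at $\zeta_0$ and $\sigma\zeta_0$ with the twistor line through $s(\zeta_0)$. By Kodaira's theorem [Ko], sections near one with normal bundle $\mathcal O(1)^{2k}$ are determined by their values at two points.

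Choose $U$ in Lemma 2.3 with connected interior, and so small that all the $n_{ab}$ stay in the open discs. Then either all the $s(x,m)$ are monopoles or none is.

Consider the connected space $\mathcal E=\widetilde{\mathcal T}_\lambda|_B\times_{T^r}\mathcal M_\lambda$. Say that real sections $s^\nu$ *converge* to $[\xi,\beta,m]\in\mathcal E$ if there are interior points $x^\nu\to\xi$ such that, over each compact set of generic directions, eventually
$$s^\nu=\bigoplus_a\tau_{x_a^\nu}\mu^\nu_a,\qquad\text{with }\mu_a^\nu\to\beta_am_a\text{ uniformly.}$$
Every point of $\mathcal E$ is a limit of real sections: take $s(x^\nu,m^0)$ in the family constructed at that point, and use Lemmas 2.2(1) and 2.3.

The part of $U$ over $B$ parametrises an open subset $\mathcal E_U\subset\mathcal E$. Any sequence of real sections converging to a point of $\mathcal E_U$ eventually belongs to the family $s(x,m)$. Indeed, over $C$ its terms are eventually $\Phi_{x^\nu}\mu$ for real $\mu\in\mathcal U$, and Lemma 2.3(2) applies with $m$ the twistor line through $\mu(\zeta_0)$.

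It follows that every point of $\mathcal E_U$ is a limit of monopoles if the family consists of monopoles, and that no point of $\mathcal E_U$ is otherwise. The set of limits of monopoles is therefore open and closed in $\mathcal E$. It is non-empty by Lemma 2.5. Hence all our families consist of monopoles.

Finally, let $\kappa_i(x)\in(S^1\times\mathbb R^3)^r$ be the element of §1.1 that acts on the fibre over $\zeta_i$ as multiplication by $\beta(\zeta_i)$. It is real-analytic in $x$. Apply the above at $(\xi,\kappa_0(\xi)^{-1}m^0)$. Then $\Psi_{\zeta_0}(x,m)=s(x,\kappa_0^{-1}m)$, since both are monopoles with the same value at $\zeta_0$. Define $F$ by
$$F(x,m)(\zeta_1)=\kappa_1\,\mu(x,\kappa_0^{-1}m)(\zeta_1).$$
This map is tame, satisfies the required identity, and equals $\kappa_1\kappa_0^{-1}m$ for $x\in B$. ∎

## 3 The compactification and its metric

### 3.1 Charts.

Restrict $\Psi_\zeta$ to $x\in V$ and $m\in\mathcal M^c_\lambda$. It is then a local diffeomorphism to $\mathcal M_k^c$, because $\oplus$ is a local diffeomorphism under which sums of roots add and resultants multiply. Call $(\xi,m)\in B_\lambda\times\mathcal M_\lambda^c$ a *$\zeta$-centre* if $\zeta$ is generic for $\xi$.

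**Lemma 3.1.** *Suppose that two sequences of interior points converge to $\zeta$-centres, possibly for different tuples $\lambda$, and have the same images under $\Psi_\zeta$. Then, along a subsequence, they differ by a fixed relabelling. Moreover, $\Psi_\zeta$ is injective near each $\zeta$-centre.*

*Proof.* Roots belonging to the same summand stay a bounded distance apart, whereas roots belonging to different summands diverge from each other. The summands of the two decompositions therefore eventually agree up to order. Each summand determines the monopole $\tau_{x_a}m_a$, and hence $x_a$ and $m_a$.

For injectivity it now suffices that $\Sigma_\lambda$ acts freely on $B$. A vector perpendicular to no $n_{ab}(\xi)$ orders the indices totally by height, and the stabiliser of $\xi$ preserves this order. ∎

A *chart* is a neighbourhood $U\subset X\times\mathcal M_\lambda^c$ of a $\zeta$-centre, together with the map $\Psi_\zeta$ on its interior. We take $U$ so small that this map is injective, $m$ stays in a compact set, the $n_{ab}$ stay away from $\zeta$, and the roots of different summands are at least $1$ apart.

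There are three elementary changes of chart, each a local diffeomorphism of manifolds with corners.

* **Relabelling** permutes the indices.

* **Merging.** At any boundary point of $U$, write $x=y+x^0$ as in (X1). Associativity of $\oplus$ gives
$$\Psi_\zeta(y+x^0,m)=\Psi_\zeta\Big(y,\big(\Psi_\zeta(x^0|_A,m|_A)\big)_{A\in\pi_1}\Big).$$
The inner maps are local diffeomorphisms at interior points. This identifies a neighbourhood of the given point with a neighbourhood of a $\zeta$-centre for $\lambda/\pi_1$.

* **Change of direction.** In Proposition 2.1, write $F_a=\tau_{v_a}F_a^c$ with $F^c_a$ centred. Then $v\in V$, and the transition map is $(x,m)\mapsto(x+v(x,m),F^c(x,m))$. This is smooth by (X3). Exchanging the two directions gives its inverse, by Lemma 3.1.

Define $\overline{\mathcal M}{}^c_k$ by attaching all charts to $\mathcal M_k^c$ along their interiors. Two boundary points are identified when they are limits of interior sequences with the same images.

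Suppose that two boundary points are so identified. Merge both to centres, change to a common generic direction, and apply Lemma 3.1. This shows that the transition map extends to a diffeomorphism between neighbourhoods of the two points, and that it is a composite of elementary changes. The identification is therefore an equivalence relation, and each chart embeds as an open set.

The space is Hausdorff. Two boundary points without disjoint neighbourhoods are limits of a common interior sequence, and so are equal. A boundary point is separated from each interior point because the roots of the denominator diverge near it. Countably many charts cover the boundary, so $\overline{\mathcal M}{}^c_k$ is a metrisable manifold with corners. The circle acts smoothly on it, by acting diagonally on $m$ in each chart.

By merging, every boundary point is a centre. Send $[\xi,\beta,m]$ to the $\zeta$-centre $\big(\xi,(\beta_a(\zeta)m_a/|\beta_a(\zeta)|)_a\big)$. By Proposition 2.1 the resulting point does not depend on the generic direction $\zeta$. With Lemma 3.1 this gives a decomposition
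$$\partial\overline{\mathcal M}{}^c_k=\bigsqcup_\lambda\big(\widetilde{\mathcal T}_\lambda|_{B_\lambda}\times_{T^r}\mathcal M^c_\lambda\big)/\Sigma_\lambda,\tag{3.1}$$
over the partitions of $k$ with at least two parts. The points of codimension one form the spaces $\mathcal I^c_\lambda$.

### 3.2 Compactness.

**Proposition 3.2.** *The space $\overline{\mathcal M}{}^c_k$ is compact.*

*Proof.* We use induction on $k$, starting with $\mathcal M_1^c=S^1$. We first show that the boundary is compact. The spaces $\mathcal I_\lambda^c$ are together dense in it, so it suffices to find a convergent subsequence of any sequence $[\xi^\nu,\beta^\nu,m^\nu]$ in one $\mathcal I^c_\lambda$.

We may assume that $(\xi^\nu,\beta^\nu)$ converges in $\widetilde{\mathcal T}_\lambda|_B$ and, by induction, that each $m_a^\nu$ converges in $\overline{\mathcal M}{}^c_{k_a}$. Choose $\zeta$ generic for all these limits, and absorb the convergent phase of $\beta^\nu_a(\zeta)$ into $m_a^\nu$. Our sequence then consists of the $\zeta$-centres $(\xi^\nu,m^\nu)$.

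For large $\nu$ we have $m_a^\nu=\Psi_\zeta(x^{a,\nu},m^{a,\nu})$, where $m^{a,\nu}$ converges and $x^{a,\nu}$ converges to a point of a free boundary. If the limit of $m_a^\nu$ is interior, we take $x^{a,\nu}$ to be a single point instead. Let $\lambda'$ be the resulting refinement of $\lambda$.

By (X1), $\xi^\nu$ and the $x^{a,\nu}$ define a point $\hat x^\nu$ of the compact space $X_{\lambda'}$. Pass to a convergent subsequence. In the limit all distances are infinite and $\zeta$ is generic, so $(\hat x^\nu,(m^{a,\nu})_a)$ converges to a $\zeta$-centre. By merging, this sequence represents the original one. Thus the boundary is compact.

Now $\mathcal M^c_k$ is a connected oriented manifold of dimension $4k-3$. It is homotopy equivalent to $\{\sum\eta_i=0\}\subset\mathrm{Rat}_k$, a smooth affine variety of complex dimension $2k-1$. Its homology therefore vanishes above degree $2k-1$, by the Andreotti–Frankel theorem. For $k\ge2$, Poincaré duality gives
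$$H^1_c(\mathcal M_k^c;\mathbb R)\cong H_{4k-4}(\mathcal M_k^c;\mathbb R)=0.$$

Choose a compactly supported smooth function $f$ on $\overline{\mathcal M}{}^c_k$ that equals $1$ near the boundary. Then $df=df'$ for some $f'$ with compact support in the interior. The function $f-f'$ is constant, and it equals $1$ because the boundary is non-empty. The compact supports of $f$ and $f'$ therefore cover $\overline{\mathcal M}{}^c_k$. ∎

### 3.3 The metric.

*Proof of Theorem B.* Work in a chart $\Psi_{\zeta_0}$, and restore the factor $\mathbb R^3$ of overall translations. Then $(x,m)\mapsto\tau_xm=(\tau_{x_a}m_a)_a$ identifies the interior of the chart with an open subset of $\mathcal M_\lambda$. Let $\Omega_\lambda(\zeta)$ be the holomorphic symplectic forms of the product metric. We express all tensors in a frame consisting of the constant fields in $x$ and analytic coordinate fields in $m$.

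Let $\zeta_1$ be any generic direction. Since $\oplus$ is symplectic, Proposition 2.1 gives
$$\Psi_{\zeta_0}^*\Omega(\zeta_1)=(\tau_xF)^*\Omega_\lambda(\zeta_1).$$
The form $\Omega_\lambda(\zeta_1)$ is invariant under $(S^1\times\mathbb R^3)^r$. After translating back by $\tau_{-x}$, the differential of $\tau_xF$ is
$$(\dot x,\dot m)\longmapsto\dot x+\partial_{\dot x}F+d_mF(\dot m),$$
where the first term is an infinitesimal translation. All three terms are tame. For $x\in B$, the middle term vanishes by (X3), and $F(x,-)$ is the action of an element of $(S^1\times\mathbb R^3)^r$. Hence $\Psi_{\zeta_0}^*\Omega(\zeta_1)$ is tame and equals $\Omega_\lambda(\zeta_1)$ on $B$.

Three choices of $\zeta_1$ determine the three Kähler forms, so these too are tame and agree on $B$ with those of the product. The metric is a rational function of the Kähler forms, regular wherever they are non-degenerate. It is therefore tame and equals the product metric on $B$. The theorem follows from (X2). ∎

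*Proof of Theorem A.* Give the local face $\{\rho_j=0\}$ of a chart the type $\lambda/\pi_j$. The elementary changes preserve types. Distinct local faces through a point have types with different numbers of parts. The faces of a given type $\lambda$ therefore form an embedded boundary hypersurface, with connected interior $\mathcal I_\lambda^c$.

By (X1) and (X3), the elementary changes preserve the maps (1.3) up to relabelling. These maps thus assemble into a map from the hypersurface of type $\lambda$ to $B_\lambda/\Sigma_\lambda$. It is locally a coordinate projection, and it is proper by Proposition 3.2. Hence it is a fibre bundle, by Ehresmann's theorem. The bundles are nested at corners by (1.3), so they form an iterated boundary fibration.

The elementary changes alter $|x|$ by a smooth function, since
$$|x+v|-|x|=\frac{2\langle x,v\rangle+|v|^2}{|x+v|+|x|}$$
is smooth whenever $v$ is. A partition of unity gives a positive function $\varrho$ such that $\varrho-|x|$ is smooth in every chart. Then $1/\varrho$ is a product of boundary defining functions.

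By Lemma 1.4, the QFB vector fields in a chart are spanned by the constant fields in $x$ and the coordinate fields in $m$. By Theorem B, the metric is smooth and positive definite in this frame near every centre, and so near every boundary point. It is therefore a QFB metric. The generator of the circle action is a QFB vector field on a compact space, so its length is bounded. ∎

**Remark 3.3.** The analytic part $g^{\rm an}$ comes from setting $\epsilon_1=\epsilon_2=0$ in Lemma 2.2. The solutions of (2.2) are then $r$ compact curves carrying meromorphic sections of $L^2$, with zeros and poles at the intersections of the curves. These are spectral data of the kind proposed in [B2] for any number of clusters, and constructed there for two.

## 4 Homology stability for the corners

A *nested partition of depth $0$* is a positive integer, which is also its charge. A *nested partition of depth $d$* is a non-empty finite unordered list of nested partitions of depth $d-1$, and its charge is the sum of their charges.

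By (3.1), an open face of codimension $d$ is specified by a tuple $\lambda$ and a chain $\pi_1<\dots<\pi_{d+1}$ with $\pi_1$ discrete, up to relabelling. This is the same as a nested partition $\mathbf t$ of depth $d$ in which, at each depth from $1$ to $d$, some list has at least two entries. We denote the face by $\mathcal I^c_{\mathbf t}$.

Define path-connected $S^1$-spaces $Y_{\mathbf t}$ recursively. In depth zero, put $Y_k=\mathcal M_k^c$. If $\mathbf t=(\mathbf t_1,\dots,\mathbf t_s)$ and $\kappa$ is the list of charges of its entries, put
$$Y_{\mathbf t}=\Big(\widetilde{\mathcal T}_\kappa\times_{T^s}\prod_jY_{\mathbf t_j}\Big)\Big/\Sigma_{\mathbf t}.$$
Here $\widetilde{\mathcal T}_\kappa$ is taken over the ordered configuration space $F_s(\mathbb R^3)$, and is the trivial circle bundle if $s=1$. The group $\Sigma_{\mathbf t}$ permutes equal entries, and the circle acts diagonally.

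**Lemma 4.1.** *There is a homotopy equivalence $\mathcal I^c_{\mathbf t}\simeq Y_{\mathbf t}$.*

*Proof.* The open face of $B$ belonging to the chain is the space of tuples $(\omega_1,\dots,\omega_d)$. Dropping the conditions on norms and centres of mass does not change its equivariant homotopy type. It then becomes a product of ordered configuration spaces, one for each list occurring in $\mathbf t$.

On this face, $n_{ab}$ is the direction between two entries of the list at which $a$ and $b$ are separated. Thus $\beta_a$ is a product of Gibbons–Manton factors, one for each list containing $a$. Substituting this into (3.1) gives the recursive description. ∎

We use the following result of Palmer and Tillmann, where $C_n(M)$ is the unordered configuration space.

**Theorem 4.2** ([PT, Proposition 2.3]). *Let $M$ be the interior of a connected manifold with non-empty boundary, and let $Y,Z$ be path-connected. Let $E_n\to C_n(M)$ be fibrations with fibres $Z^n\times Y$, whose monodromy is, up to homotopy, the permutation action on $Z^n$. Suppose that maps $E_n\to E_{n+1}$ cover the stabilisation maps and, on fibres over basepoints, insert a basepoint of $Z$. Then these maps are isomorphisms on homology with field coefficients in degrees at most $n/2$.*

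*Proof of Theorem C.* The first part adapts the argument of [PT, §3]. Stabilise a configuration by adding a point below all the others. The new directions $n_{ab}$ lie in fixed hemispheres, over which $SO(3)\to S^2$ is trivial. Labelling the new point by a basepoint of $Y_{\mathbf u}$ therefore defines a map $Y_{\mathbf t[n]}\to Y_{\mathbf t[n+1]}$.

This is a map of bundles over the space of positions of $\mathbf t_1,\dots,\mathbf t_s$. The fibre $E_n$ is itself a bundle over $C_n(M)$, where $M$ is the complement of $s$ points in $\mathbb R^3$. That bundle has fibre $Y_{\mathbf u}^n\times\prod_jY_{\mathbf t_j}$ and structure group $T^{n+s}\rtimes\Sigma_n$. The torus is connected, so the monodromy is the permutation action.

By Theorem 4.2, $H_i(E_{n+1},E_n)$ vanishes for $i\le n/2$ with any field coefficients. The relative Serre spectral sequence gives the same vanishing for $(Y_{\mathbf t[n+1]},Y_{\mathbf t[n]})$. The integral homology groups of this pair are finitely generated, so they also vanish for $i\le n/2$. With Lemma 4.1, this proves the first assertion.

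Now let $\mathbf t=((1,\dots,1),(1))$, and write $Y=Y_{(1,\dots,1)}$, with $n\ge2$ entries. Up to homotopy, $Y_{\mathbf t}$ is the bundle over $S^2$ with fibre $Y\times S^1$ associated to circle bundles of Euler numbers $2$ and $-2n$.

An orbit of the circle in $Y$ is the diagonal of a torus fibre $T^n$. The $n$ factors of this torus are permuted transitively by monodromy, so they all represent one class $e\in H_1(Y)$, and the orbit represents $ne$. The Wang sequence now gives
$$H_1(Y_{\mathbf t})\cong\big(H_1(Y)\oplus\mathbb Z\big)\big/\big\langle\,2n\,(e,-1)\,\big\rangle\cong H_1(Y)\oplus\mathbb Z/2n .\qquad∎$$
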